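\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\tX{\widetilde{X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\renewcommand{\labelenumi}{\rm(\arabic{enumi})}

\title[Dynamical degrees of automorphisms]
{Descending chain condition for dynamical degrees of automorphisms on projective varieties}
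\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dynamical degrees, and hence the topological entropies, of all automorphisms on all smooth complex projective varieties of a given dimension form a well-ordered set.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$ and $f \colon X \longrightarrow X$ an automorphism.
The dynamical degrees $\lambda_{0}(f), \dots, \lambda_{n}(f)$ are the exponential growth rates of the degrees of the iterates of $f$.
If $X$ is smooth, the topological entropy of $f$ is $\max_{i} \log \lambda_{i}(f)$ by theorems of Gromov and Yomdin \cite{gromov, yomdin}.
A basic problem is to understand how these numbers are distributed when $X$ and $f$ vary and only $n$ is fixed.

For surfaces the answer is known.
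McMullen showed that the smallest value of $\lambda_{1}(f)>1$ is Lehmer's number, and that there are bounded increasing sequences of values \cite{mcm}.
Blanc and Cantat proved that there is no infinite decreasing sequence, even for birational maps \cite{bc}.
These results depend on the classification of surfaces and on the hyperbolic geometry of the intersection form.
In higher dimension, Xie proved that dynamical degrees are lower semicontinuous, so that they form a well-ordered set within any one algebraic family of maps \cite{xie}.
Automorphisms in a given dimension are far from forming such a family, and Xie asks whether dynamical degrees have even a gap above $1$ depending only on the dimension \cite[\S 1.6]{xie}.

We settle the well-ordering problem for automorphisms, in every dimension and for all dynamical degrees.

\begin{thm}\label{main}
Let $n$ be a positive integer. The set of the numbers $\lambda_{i}(f)$, where $f$ is an automorphism on a complex projective variety of dimension $n$ and $0 \leq i \leq n$, is a well-ordered subset of $\R$.
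In particular, the topological entropies of automorphisms on smooth complex projective varieties of dimension $n$ form a well-ordered set.
\end{thm}

\begin{rmk}
Equivalently, for every real number $\lambda$ there is $\eta=\eta(n,\lambda)>0$ such that no such dynamical degree lies in $(\lambda, \lambda+\eta)$.
The case $\lambda=1$ answers Xie's question for automorphisms.
We do not treat general rational maps.
By McMullen's examples, ``well-ordered'' cannot be improved to ``closed and discrete''.
The dimension must be fixed, since $(x_{1}, \dots, x_{m}) \mapsto (x_{2}, \dots, x_{m}, f(x_{1}))$ has first dynamical degree $\lambda_{1}(f)^{1/m}$.
\end{rmk}

The paper is arranged in the following way.
In \S \ref{sec:deg}, we pass to the generic fiber of a minimal invariant fibration, on which $f$ acts semilinearly, and we extend Xie's theorem to semilinear maps of bounded degree.
In \S \ref{sec:pol}, we use minimal models to find a $\Q$-divisor $A$ which is almost invariant under $f$ and has bounded volume and large Seshadri constant.

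The main obstacle is that the denominator of $A$ is not bounded, so the varieties need not lie in a bounded family. This happens already for abelian varieties.
In \S \ref{sec:pic}, we show that $A$ nevertheless bounds the Picard number, up to divisors of bounded degree.
The closest earlier result is Xu's bound for the Picard numbers of smooth varieties with numerically trivial canonical class \cite{xu}.
In \S \ref{sec:prf}, we deduce that either $f$ has a model of bounded degree or its dynamical degrees lie in a finite set, and we finish the proof.

\vspace{15pt}
{\bf Notation and Terminology.}
\begin{itemize}
\item We work over $\C$, or over a field isomorphic to $\C$, except in the parts of \S \ref{sec:pic} where we say otherwise.
\item $N^{1}(X)$ denotes the lattice of numerical classes of Cartier divisors.
\item $\Q$-Cartier divisors are identified with their pull-backs to higher models and to covers. We write $D \leq D'$ if $D'-D$ is pseudo-effective on a common model.
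\item Siu's inequality says that $M \leq d\, \frac{M \cdot A^{d-1}}{A^{d}} A$ if $M$ is nef and $A$ is nef and big on a $d$-dimensional projective variety \cite[Theorem 2.2.15]{laz}.
\item For $A$ nef and big, $\eps(A)$ is the Seshadri constant of $A$ at a very general point.
\item A birational contraction is a birational map whose inverse contracts no divisor.
\item Let $X$ be a normal projective variety of dimension $d$ with a given nef and big $\Q$-divisor $A$.
\begin{itemize}
\item We set $\deg D=D \cdot A^{d-1}$. The degree of a rational function is the degree of its polar divisor.
\item An open subset is big if its complement has codimension at least two. Slopes $\mu$, $\mu_{\max}$, $\mu_{\min}$ of torsion free sheaves on big open subsets are taken with respect to $\deg$.
\item $\Omega_{X}^{[1]}$ is the reflexive hull of $\Omega_{X}$.
\end{itemize}
\item $O(1)$ stands for a quantity bounded in terms of the constants fixed in the statement under discussion. It never depends on the variety or on the map.
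\end{itemize}

\section{Dynamical degrees of twisted maps}\label{sec:deg}

\subsection{Twisted maps}

\begin{defn}
Let $X$ be a projective variety of dimension $d$.
A twisted birational map of $X$ is a birational self-map $f$ of the scheme $X$ such that $f^{*}$ maps the ground field onto itself.
It is a twisted automorphism if it is an automorphism of the scheme $X$.
For a nef and big divisor $H$, we set
\[
\delta_{i}(f;m)=((f^{m})^{*}H)^{i} \cdot H^{d-i}, \qquad \lambda_{i}(f)=\lim_{m \to \infty} \delta_{i}(f;m)^{1/m}.
\]
\end{defn}

\begin{rmk}\label{basic}
Twisted maps preserve intersection numbers and the usual notions of positivity.
The limit $\lambda_{i}(f)$ exists and depends neither on the birational model nor on $H$ (cf. \cite{ax, dang}).
The sequence $\log \lambda_{i}(f)$ is concave, it vanishes for $i=0,d$, and $\lambda_{i}(f^{-1})=\lambda_{d-i}(f)$.
In particular, $\lambda_{1}(f^{\pm 1}) \leq \lambda_{i}(f)^{d}$ for $0<i<d$.
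\end{rmk}

\begin{rmk}\label{eigen}
A twisted automorphism $f$ acts on $N^{1}(X)$ with spectral radius $\lambda_{1}(f)$.
By the Jordan decomposition, $\delta_{i}(f;m)$ is an exponential polynomial in $m$.
Hence $\lambda_{i}(f)$ is the absolute value of a product of $i$ eigenvalues of this action.
\end{rmk}

Let $\pi \colon \cX \longrightarrow B$ be a surjective morphism with connected fibers between smooth projective varieties.
Let $\varphi$ and $g$ be automorphisms on $\cX$ and $B$ with $\pi \circ \varphi=g \circ \pi$.
Extend $g^{*}$ to an automorphism of an algebraic closure $K$ of $\C(B)$, and note that $K \simeq \C$.
Then $\varphi$ induces a twisted automorphism $f$ on the smooth projective variety $X=\cX \times_{B} \Spec K$.
The Galois group of $K/\C(B)$ also acts on $X$ by twisted automorphisms.
The numbers $\lambda_{i}(f)$ are the relative dynamical degrees of $\varphi$, and the product formula \cite{dn, dang} reads
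\begin{align}\label{product}
\lambda_{l}(\varphi)=\max_{i+j=l} \lambda_{i}(f) \lambda_{j}(g).
\end{align}

\begin{defn}
We call $(X,f)$ a primitive system of dimension $d$ if it arises in this way, $d=\dim X>0$, and every $\varphi^{*}$-stable field between $\C(B)$ and $\C(\cX)$ has transcendence degree $0$ or $d$ over $\C(B)$.
\end{defn}

\begin{rmk}\label{descent}
Let $(X,f)$ be a primitive system.
By Galois descent, a field between $K$ and $K(X)$ which is stable under $f^{*}$ and under the Galois group has transcendence degree $0$ or $d$ over $K$.
\end{rmk}

\begin{lem}\label{reduction}
Every automorphism on a projective variety of positive dimension is birationally conjugate to an automorphism $\varphi$ as above for which $(X,f)$ is a primitive system.
\end{lem}
\begin{proof}
Among the stable proper subfields of the function field which contain $\C$ and are algebraically closed in the function field, take one of maximal transcendence degree.
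It defines an invariant rational fibration.
The closures of its general fibers are parametrized birationally by a closed subvariety of the Chow variety, and the automorphism acts on this subvariety.
Let $B$ be an equivariant resolution of it, and let $\cX$ be an equivariant resolution of the graph of the rational map to $B$.
\end{proof}

\subsection{Twisted maps of bounded degree}

We need the following estimate of Hu. It is proved in \cite{hu} for abstract sequences of nef classes, so it applies to the classes $(f^{m})^{*}H$.

\begin{thm}[{\cite[Theorem 2.6]{hu}}]\label{huthm}
Let $f$ be a twisted birational map and $H$ a nef and big divisor with $b^{-1}H \leq f^{*}H \leq bH$.
Put $u_{i}(m)=\log \delta_{i}(f;m)$. Then for $0<i<d$ and $m \geq 1$,
\begin{multline*}
|u_{i}(m+1)-2u_{i}(m)+u_{i}(m-1)| \\
\leq 2i(d-i)b^{2d+4} \exp \Bigl( \frac{u_{i-1}(m)+u_{i+1}(m)}{2}-u_{i}(m) \Bigr).
\end{multline*}
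\end{thm}

For untwisted maps, the next proposition is due to Xie \cite{xie}.
Twisted maps of bounded degree do not form a family of finite type, and we use the basis theorem for difference ideals instead.

\begin{prop}\label{bounded}
Fix $d$, $r$, and $e$. Consider the twisted birational maps $f$ of $d$-dimensional varieties $X \subset \P^{r}$ such that $(H+f^{*}H)^{d} \leq e$, where $H$ is the hyperplane class.
Their dynamical degrees form a well-ordered set.
\end{prop}
\begin{proof}
Suppose that $\lambda_{l}(f_{j})$ is strictly decreasing for some $l$ and some sequence $f_{j}$ of such maps.
Let $\sigma_{j}$ be the automorphism of $\C$ induced by $f_{j}^{*}$.
If $x$ denotes the affine coordinates, then $f_{j}^{*}x$ defines an ordinary birational map $X_{j} \dashrightarrow X_{j}^{\sigma_{j}}$.
Its graph in $\P^{r} \times \P^{r}$ has degree at most $e$.
After passing to a subsequence, the Chow points $c_{j}$ of these graphs lie in one affine scheme $T \subset \mathbb{A}^{s}$ of finite type over $\Q$.

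The chain $(c_{j}, \sigma_{j}c_{j}, \dots, \sigma_{j}^{m-1}c_{j})$ lies in the constructible subset of $T^{m}$ which parametrizes composable chains of graphs of birational maps.
The number $\delta_{i}(f_{j};m)$ is the $i$-th degree of the composite.
This degree is a constructible function of the chain, and it does not increase when one chain specializes to another.
Indeed, over a discrete valuation ring each map in the chain is an isomorphism at the generic point of the special fiber.
So the graph of the special composite is a component of the specialization of the graph of the generic composite.

Fix a non-principal ultrafilter on the indices; ``almost all'' refers to it.
The ultrapower of $\C$ is isomorphic to $\C$. It carries the automorphism $\sigma_{\infty}=(\sigma_{j})$, and the point $c_{\infty}=(c_{j})$ defines a twisted birational map $f_{\infty}$.
By constructibility, for each $m$ we have
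\begin{align}\label{agree}
\delta_{i}(f_{j};m)=\delta_{i}(f_{\infty};m) \quad \text{for almost all $j$.}
\end{align}
Let $\mathfrak{p}_{j}$ be the ideal of difference polynomials over $\Q$ in $s$ variables which vanish at $(c_{j}, \sigma_{j})$.
These are reflexive prime difference ideals.
By the Ritt--Raudenbush basis theorem \cite[Chapter 3]{cohn}, $\mathfrak{p}_{\infty}$ is the smallest perfect difference ideal containing some finite set.
Hence $\mathfrak{p}_{\infty} \subset \mathfrak{p}_{j}$ for almost all $j$, and for such $j$ we get
\begin{align}\label{special}
\delta_{i}(f_{j};m) \leq \delta_{i}(f_{\infty};m) \quad \text{for all $i$ and $m$.}
\end{align}

Put $\ell_{i}=\log \lambda_{i}(f_{\infty})$.
We claim that for every $\eta>0$ and every $i$, we have $\log \lambda_{i}(f_{j}) \geq \ell_{i}-\eta$ for almost all $j$.
By concavity, it is enough to treat the indices with $2\ell_{i}>\ell_{i-1}+\ell_{i+1}$.
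We may assume $\gamma=\ell_{i}-(\ell_{i-1}+\ell_{i+1})/2-2\eta>0$.
By Siu's inequality, Theorem \ref{huthm} applies to all our maps with $b=de$. Let $M=2i(d-i)b^{2d+4}$.
For $f_{\infty}$, the second differences of $u_{i}$ decay exponentially, so the first differences converge to $\ell_{i}$.
Thus there is $m_{0}$ with $M\sum_{m \geq m_{0}} \exp(-\gamma m) \leq \eta/2$ such that $f_{\infty}$ satisfies
\begin{gather*}
u_{i}(m_{0}) \geq (\ell_{i}-\eta)m_{0}, \qquad u_{i}(m_{0})-u_{i}(m_{0}-1) \geq \ell_{i}-\eta/2, \\
u_{i \pm 1}(m) \leq (\ell_{i \pm 1}+\eta)m \quad \text{for $m \geq m_{0}$.}
\end{gather*}
By (\ref{agree}) and (\ref{special}), almost all $f_{j}$ satisfy the same inequalities.
For such $f_{j}$, the second difference at $m \geq m_{0}$ is at most $M\exp(-\gamma m)$ in absolute value as long as $u_{i}(m) \geq (\ell_{i}-\eta)m$.
By induction, $u_{i}(m+1)-u_{i}(m) \geq \ell_{i}-\eta$ for all $m \geq m_{0}$. This proves the claim.

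The claim and (\ref{special}) give $\lambda_{l}(f_{j}) \leq \lambda_{l}(f_{\infty}) \leq \lim_{k} \lambda_{l}(f_{k})$ for almost all $j$.
This is impossible for a strictly decreasing sequence.
\end{proof}

\section{Almost invariant polarizations}\label{sec:pol}

Let $X$ be a smooth projective variety of dimension $d$.
By an adjoint divisor we mean a big $\Q$-divisor of the form $D=K_{X}+L$ with $L$ ample.

\begin{thm}[\cite{bchm}]\label{bchm}
For an adjoint divisor $D$, there is a birational contraction $X \dashrightarrow X_{D}$ to a $\Q$-factorial normal projective variety such that:
\begin{enumerate}
\item the push-forward $A_{D}$ of $D$ is semiample and big;
\item on a common resolution, $D-A_{D}$ is effective and exceptional over $X_{D}$;
\item the contracted prime divisors are exactly those in the stable base locus $\mathbf{B}(D)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{adjoint}
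Let $D$ and $D'$ be adjoint divisors and $c>0$ a rational number.
\begin{enumerate}
\item $A_{D}$ is the largest nef class, on any model, which is $\leq D$. In particular, its formation commutes with twisted automorphisms, and $D \leq cD'$ implies $A_{D} \leq cA_{D'}$.
\item Let $E$ be a prime divisor on $X$ which is not contained in $\mathbf{B}(cD'-D)$. Then its strict transform satisfies $A_{D}^{d-1} \cdot E \leq c^{d-1} A_{D'}^{d-1} \cdot E$.
\item If $0<t<\eps(A_{D})$, then $D+\frac{t}{d+1}K_{X}$ is pseudo-effective.
\item Every subsheaf $S \subset \Omega_{X}$ satisfies $c_{1}(S) \leq D$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $M \leq D$ be nef on a model $q \colon W \longrightarrow X_{D}$. Then $q_{*}M \leq A_{D}$, and $M \leq q^{*}q_{*}M$ by the negativity lemma.

(2) By Theorem \ref{bchm}, $A_{D}^{d-1} \cdot E$ is the restricted volume $\vol_{X|E}(D)$ (cf. \cite{elmnp}).
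Multiplication by a section which does not vanish on $E$ gives $\vol_{X|E}(D) \leq \vol_{X|E}(cD')$.

(3) We may assume that $t$ is rational. For $k$ sufficiently divisible, $kD$ separates $tk$-jets at a general point.
So the bundle of $tk$-jets of $\cO_{X}(kD)$ is generically generated by global sections, and its determinant is effective.
This determinant is a positive multiple of $kD+\frac{tk}{d+1}K_{X}$.

(4) Write $D \sim_{\Q} K_{X}+\Delta$ with $(X,\Delta)$ log smooth and klt.
As $D$ is pseudo-effective, every quotient of the orbifold cotangent bundle of $(X,\Delta)$ has non-negative degree on movable classes \cite[Theorem 1.3]{cp}.
This bundle contains the pull-back of $\Omega_{X}$ and has determinant $D$.
Hence $D-c_{1}(S)$ is non-negative on movable classes, and it is pseudo-effective by \cite{bdpp}.
\end{proof}

It is well known that a Seshadri constant which is small compared with the volume produces a fibration (cf. \cite{ekl, hk, ai}).
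We run this argument in a way that makes the fibration invariant.

\begin{lem}\label{nogap}
Let $(X,f)$ be a primitive system of dimension $d$.
Let $A$ be a nef and big $\Q$-divisor on a smooth model $W$ of $X$ whose class is Galois invariant, and suppose $f^{*}A \leq bA$ with $b \geq 1$.
Then $A^{d} \leq (2db^{d}\eps(A))^{d}$.
\end{lem}
\begin{proof}
By a $t$-family we mean an irreducible family of pointed irreducible curves $(\Sigma,y)$ on $W$ such that the points $y$ are dense and $A \cdot \Sigma \leq t \mult_{y}\Sigma$.
Let $F_{t} \subset K(X)$ be the field of functions which are constant on the general member of every $t$-family.
It is Galois stable and algebraically closed in $K(X)$, it decreases with $t$, and $F_{t} \neq K(X)$ for $t>\eps(A)$.
The map $f$ sends $t$-families to $bt$-families, so $f^{*}F_{bt} \subset F_{t}$.
Two consecutive fields among $F_{2b^{i}\eps(A)}$, $0 \leq i \leq d$, coincide.
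By Remark \ref{descent}, we get $F_{t}=K$ for $t=2b^{d}\eps(A)$.

Suppose $A^{d}>(dt)^{d}$. By counting dimensions, there are an integer $k>0$, an affine open set $U \subset W$, and a divisor $\mathcal{D} \in |\mathrm{pr}_{1}^{*}(kA)|$ on $W \times U$ with multiplicity greater than $kdt$ along the diagonal.
We claim that every proper subvariety $V \subset W \times U$ containing the diagonal is strictly contained in a subvariety $V'$ with
\[
\mult_{V'}\mathcal{D} \geq \mult_{V}\mathcal{D}-kt.
\]
Starting from the diagonal, we then reach $W \times U$ with positive multiplicity in at most $d$ steps, which is absurd.

Let $V^{y} \subset U$ be the fiber of $V$ over $y \in W$.
Suppose that $\Sigma \times V^{y} \subset V$ for the general member $(\Sigma,y)$ of every $t$-family.
Then $V^{y} \subset V^{y'}$ for general $y' \in \Sigma$, and equality holds because both are general fibers.
Since $F_{t}=K$, the Chow point of the closure of $V^{y}$ is independent of $y$.
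As $V$ contains the diagonal, this forces $V=W \times U$, a contradiction.

Hence there are a $t$-family $T$ and a component of $T \times_{W} V$, dominating both factors, whose curves $\Sigma \times \{u\}$ sweep out a subvariety $V' \supsetneq V$.
Since $V'$ dominates $W$, the differentiation lemma \cite[Proposition 2.3]{ekl} gives $\mathcal{D}' \in |\mathrm{pr}_{1}^{*}(kA)|$ which does not contain $V'$ and has
$\mult_{V}\mathcal{D}' \geq \mult_{V}\mathcal{D}-\mult_{V'}\mathcal{D}$.
Intersecting with a general curve $\Sigma \times \{u\}$, we get $\mult_{V}\mathcal{D}' \cdot \mult_{y}\Sigma \leq kA \cdot \Sigma$. The claim follows.
\end{proof}

\begin{defn}\label{controlled}
Let $X$ be a $\Q$-factorial normal projective variety of dimension $d$ and $A$ a nef and big $\Q$-divisor on $X$.
We say that $(X,A)$ is $C$-controlled if
\begin{enumerate}
\item $A^{d} \leq C$ and $\eps(A)>d+1$;
\item $-K_{X} \leq A$, and $c_{1}(S) \leq A$ for every subsheaf $S \subset \Omega_{X}^{[1]}$.
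\end{enumerate}
\end{defn}

\begin{prop}\label{polarization}
Fix integers $d, a \geq 2$.
Let $(X,f)$ be a primitive system of dimension $d$ such that $\lambda_{1}(f^{\pm 1})<a$ and $K_{X}$ is not big.
Then there are adjoint divisors $D, D'$ on $X$ and a rational number $t \geq 1$ such that $A=tA_{D}$ and $A'=tA_{D'}$ satisfy the following.
\begin{enumerate}
\item The class of $A$ is Galois invariant, and $(2a)^{-1}A \leq f^{*}A \leq 2aA$.
\item $(X_{D},A)$ is $O(1)$-controlled.
\item $X_{D} \dashrightarrow X_{D'}$ is a birational contraction, and $A' \leq A \leq 2a^{2}A'$.
\item For every prime divisor $E$ on $X$, either $f(E)$ is contracted on $X_{D'}$, or $A^{d-1} \cdot f(E) \leq (2a)^{d-1}A^{d-1} \cdot E$.
\end{enumerate}
\end{prop}
\begin{proof}
Take an ample divisor $H$ coming from the total space $\cX$, and a rational number $a_{1}$ with $\lambda_{1}(f^{\pm 1})<a_{1}<a$.
The series $\sum_{m \in \Z} a_{1}^{-|m|}(f^{m})^{*}H$ converges in $N^{1}(X)_{\R}$.
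A sufficiently long partial sum $L$ is a Galois invariant ample $\Q$-divisor such that $aL-(f^{\pm 1})^{*}L$ are ample.
Let $s_{0}$ be the least $s \geq 0$ such that $K_{X}+sL$ is pseudo-effective.
For a rational number $s>s_{0}$, to be chosen below, put
\[
L'=(f^{-1})^{*}L, \qquad D=K_{X}+2asL, \qquad D'=K_{X}+2sL'.
\]
Since $f^{*}K_{X}=K_{X}$ and $a \geq 2$, we have
\begin{align}\label{compare}
2aD-(f^{\pm 1})^{*}D=(2a-1)(K_{X}+2sL)+(\text{ample}).
\end{align}
Thus (1) follows from Lemma \ref{adjoint}(1).

The divisor $D-D'$ is ample, so $\mathbf{B}(D) \subset \mathbf{B}(D')$ and $X_{D} \dashrightarrow X_{D'}$ is a birational contraction.
Since $L \leq aL'$ and $K_{X}+sL'$ is pseudo-effective, $D \leq K_{X}+2a^{2}sL' \leq 2a^{2}D'$. This gives (3).

If $E \subset \mathbf{B}(K_{X}+2sL)$, then $f(E) \subset \mathbf{B}(D')$.
Otherwise, by (\ref{compare}), Lemma \ref{adjoint}(2) applies to $f^{*}D$ and $D$ with $c=2a$. This gives (4).

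Now we choose $s$ so that $\eps(A_{D}) \leq 4a(d+1)$.
If $s_{0}=0$, any small $s$ works, because $\eps(A_{D})^{d} \leq \vol(D)$ tends to $\vol(K_{X})=0$.
If $s_{0}>0$, take $s<2s_{0}$. Then Lemma \ref{adjoint}(3) gives $1+\eps(A_{D})/(d+1) \leq 2as/s_{0}<4a$.
Choose $t \geq 1$ with $d+1<\eps(tA_{D}) \leq 4a(d+1)$.
Then $A^{d}=O(1)$ by Lemma \ref{nogap}.
Definition \ref{controlled}(2) follows by push-forward from Lemma \ref{adjoint}(4) and from the pseudo-effectivity of $K_{X}+D=2(K_{X}+asL)$.
\end{proof}

\section{Picard Number Theorem}\label{sec:pic}

The goal of this section is the following theorem. It involves no dynamics, and no assumption is made on the denominator of $A$.

\begin{thm}\label{picard}
Fix $d \geq 2$ and $C \geq 1$. There is an integer $C'$ such that every $C$-controlled pair $(X,A)$ of dimension $d$ has the following properties.
\begin{enumerate}
\item There is a reduced divisor $R$ with $\deg R \leq C'$ whose components span a subspace of codimension at most $C'$ in $N^{1}(X)_{\Q}$.
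\item Let $X \dashrightarrow X'$ be a birational contraction to a normal projective variety, and $A'$ a nef $\Q$-Cartier divisor on $X'$ with $A' \leq A \leq CA'$. Then every contracted prime divisor $E$ has $\deg E \leq C'$.
\end{enumerate}
\end{thm}

\begin{rmk}
Jets along the diagonal are used to bound Picard numbers and Hodge numbers of Calabi--Yau varieties in \cite{xu}.
The idea of studying a small rational polarization through the diagonal and through Frobenius push-forwards comes from \cite{oai}; see also \cite{index}.
We do not use the results of these papers.
\end{rmk}

We will apply (1) through the following corollary. Its proof is the argument of Darboux and Jouanolou, which was brought into dynamics by Cantat \cite{cantat}.

\begin{cor}\label{function}
In Theorem \ref{picard}, let $E_{1}, \dots, E_{C'+d+1}$ be distinct prime divisors not contained in $R$.
Then there is a non-constant rational function of degree at most $C+d \deg(R+\sum E_{i})$.
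\end{cor}
\begin{proof}
There are $d+1$ linearly independent numerically trivial $\Q$-divisors supported on $B=R+\sum E_{i}$.
Their pull-backs to a log resolution are residues of logarithmic $1$-forms.
So $\Omega_{X}^{[1]}(B)$ has $d+1$ sections which are linearly independent over $\C$.
Take a maximal subset $\eta_{1}, \dots, \eta_{r}$ of them which is independent over $\C(X)$, and write one of the others as $\sum \phi_{i}\eta_{i}$.
Some $\phi_{i}$ is non-constant.
It is a ratio of two sections of $(\det S)(rB)$, where $S \subset \Omega_{X}^{[1]}$ is the saturated subsheaf generically spanned by the $\eta_{i}$.
Finally, $\deg S \leq A^{d} \leq C$.
\end{proof}

To prove Theorem \ref{picard}, we may add a small ample divisor to $A$ and double $C$.
So from now on $A$ is ample, and $O(1)$ depends only on $d$ and $C$.
By Definition \ref{controlled}, we have
\begin{align}\label{slopes}
-A \leq K_{X} \leq A, \qquad -2A^{d} \leq \mu_{\min}(\Omega_{X}^{[1]}) \leq \mu_{\max}(\Omega_{X}^{[1]}) \leq A^{d}.
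\end{align}
On the blow-up of a general point $x$, with exceptional divisor $E_{x}$, the divisor $A-E_{x}$ is ample.
Hence every effective divisor $D$ satisfies
\begin{align}\label{mult}
\mult_{x}D \leq \deg D.
\end{align}
Since ampleness is an open condition, (\ref{mult}) also holds on general reductions of $X$ modulo $p$.

\subsection{Counting Sections}

The first estimate is rough, but it holds for $X$ and for its general reductions alike.

\begin{lem}\label{sections}
Let $\mathcal{F}$ be a torsion free sheaf of rank $r$ on a big open subset $U$, with $\mu_{\max}(\mathcal{F}) \leq \mu$ and $\mu \geq 0$. Then $h^{0}(U,\mathcal{F}) \leq 2r(2\mu+1)^{d}$.
\end{lem}
\begin{proof}
Let $V$ be a finite dimensional space of sections, generating a subsheaf $\mathcal{F}'$ of rank $r'>0$. Put $q=\lfloor 2\mu \rfloor+1$.
The subspace $V' \subset V$ of sections which vanish to order at least $q$ at a general point $x$ has codimension at most $r'q^{d}$.
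Let $r''$ be the rank of the sheaf generated by $V'$.
Take $r''$ generically independent sections in $V'$ and complete them to $r'$ such sections in $V$.
Their wedge product is a section of $\det \mathcal{F}'$ vanishing to order at least $qr''$ at $x$.
By (\ref{mult}), $qr'' \leq r'\mu$, so $r''<r'/2$. Now replace $V$ by $V'$ and repeat.
\end{proof}

The second one is the Le Potier--Simpson estimate in the form of \cite[Theorem 3.3]{langer}.
Let $H$ be very ample on the normal variety $X$, and let $\mathcal{F}$ be torsion free of rank $r$ with maximal $H$-slope at most $\mu H^{d}$, where $\mu \geq 0$. Then
\begin{align}\label{lps}
h^{0}(X,\mathcal{F}) \leq rH^{d} \binom{\mu+\log (r+1)+d}{d}.
\end{align}

Fix a resolution $\tX \longrightarrow X$. Let $P=\P(\Omega_{\tX})$ be the bundle of rank one quotients, and let $\xi$ be its tautological divisor.

\begin{lem}\label{symmetric}
There are an integer $j>0$, a positive rational number $c=O(1)$, and a linear subsystem of $|j(\xi+cA)|$ whose restriction to a general fiber of $P \longrightarrow \tX$ has multiplicity less than $j/(d+1)$ at every point.
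\end{lem}
\begin{proof}
Let $b$ be a positive integer, and let $k$ be sufficiently large and divisible. Put $V=H^{0}(\tX,kA)$.
Filter $H^{0}(\tX,bkA) \otimes V$ by the order of vanishing along the diagonal of $\tX \times \tX$.
The $j$-th graded piece $W_{j}$ is a space of sections of $\Sym^{j}\Omega_{\tX} \otimes \cO((b+1)kA)$. Let $r_{j}$ be the rank of the subsheaf that it generates.
Let $v_{j}$ be the dimension of the $j$-th graded piece of $V$ for the order of vanishing at a general point.
Then $r_{j} \leq v_{j}$.
Moreover $v_{j}=0$ for $j>Ck$ by (\ref{mult}), and $v_{j}$ is the rank of $\Sym^{j}\Omega_{\tX}$ for $j \leq k$ because $\eps(A)>1$.

By (\ref{slopes}), the sheaf generated by $W_{j}$ on $X$ has $\mu_{\max} \leq (b+C+1)kA^{d}$.
We apply (\ref{lps}) with $H$ a fixed multiple of $A$. Since $\log (r_{j}+1)=o(k)$, we get
\[
h^{0}(bkA) \sum_{j} v_{j}=\sum_{j} \dim W_{j} \leq \frac{A^{d}}{d!}\bigl((b+C+2)k\bigr)^{d} \sum_{j} r_{j}.
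\]
Hence $\sum_{j}(v_{j}-r_{j}) \leq O(1)k^{d}/b$.
So $v_{j}-r_{j} \leq O(1)j^{d-1}/b$ for some $j$ with $k/2 \leq j \leq k$.
On the other hand, the forms of degree $j$ on $\P^{d-1}$ with multiplicity at least $j/(d+1)$ at a given point have codimension at least $(j/(d+1))^{d-1}/(d-1)!$.
Therefore $W_{j}$ has the required property for a suitable $b=O(1)$, with $c=(b+1)k/j$.
\end{proof}

\subsection{Vector Fields on a Cover}

First, we improve the linear system so that its base locus is bounded by a divisor coming from the base.

\begin{lem}\label{system}
There are an integer $m>0$, divisors $D$ and $B$ on $\tX$ with $B$ effective, and a linear subsystem $\mathfrak{d} \subset |m\xi+D|$ defining a generically finite map on $P$, such that:
\begin{enumerate}
\item the push-forwards of $D$, $-D$, and $B$ to $X$ are $\leq O(1)mA$;
\item over a big open subset of $\tX$, the base ideal of $\mathfrak{d}$ contains $\cO_{P}(-B)$.
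\end{enumerate}
\end{lem}
\begin{proof}
The linear system in Lemma \ref{symmetric} defines a positively curved singular metric $e^{-\psi}$ on $\xi+cA$, and $e^{-(d+1)\psi}$ is integrable on a general fiber.
Put $\Lambda=K_{\tX}+(d+1)cA$, so that $K_{P/\tX}+(d+1)(\xi+cA)=\xi+\Lambda$.
We use the positivity of the $L^{2}$ metric on the direct image of a relative adjoint bundle twisted by a multiplier ideal \cite{pt}, \cite[Theorem 21.1]{hps}.
This statement is local on the base, so a twist by a $\Q$-divisor on $\tX$ is harmless.
In our case the direct image is a subsheaf of full rank of $\Omega_{\tX} \otimes \Lambda$.
We obtain a singular Hermitian metric $h$ on the dual bundle $T_{\tX} \otimes \Lambda^{-1}$, positive definite almost everywhere, such that $\log |v|_{h}^{2}$ is plurisubharmonic on the total space.

Thus $\psi'=\log |v|_{h}^{2}$ is a plurisubharmonic weight on $\xi+\Lambda$, and $\phi=\log \det h$ is a plurisubharmonic weight on $K_{\tX}+d\Lambda$ (cf. \cite[Proposition 25.1]{hps}).
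The eigenvalues of $h$ are locally bounded above, so the smallest one is at least a constant times $\det h$.
Hence $\psi'-\phi$ is locally bounded below, and the multiplier ideals satisfy $\mathcal{J}(q\psi') \supset \mathcal{J}(q\phi)\cO_{P}$ for all $q>0$.

By uniform global generation \cite[Chapter 6]{dem}, there is an ample divisor $G=g\xi+G_{1}$, with $G_{1}$ from $\tX$, such that $\cO_{P}(q(\xi+\Lambda)+G) \otimes \mathcal{J}(q\psi')$ is globally generated for all sufficiently divisible $q$.
Let $\mathfrak{d}$ be given by its sections. After adding a very ample divisor to $G$, it defines a generically finite map.
Put $m=q+g$ and $D=q\Lambda+G_{1}$, and let $B$ be the divisorial part of $\mathcal{J}(q\phi)$. Then (2) holds.
The coefficients of $B$ are at most the generic Lelong numbers of $q\phi$, so $B \leq q(K_{\tX}+d\Lambda)$ by Siu's decomposition.
For large $q$, (1) follows from (\ref{slopes}).
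\end{proof}

\begin{prop}\label{cover}
There are a finite surjective morphism $\nu \colon Y \longrightarrow X$ from a normal variety, a positive rational number $c=O(1)$, an integer $n>0$, and a Cartier divisor $N$ on $Y$ with the following properties.
\begin{enumerate}
\item $H=ncA$ is a very ample Cartier divisor, and $\nu^{*}H \sim nN$.
\item There is a homomorphism $\alpha \colon \nu^{*}\Omega_{X} \longrightarrow \cO_{Y}(N)^{\oplus d}$ and, over the smooth locus of $X$, a homomorphism $\beta \colon \cO_{Y}(N)^{\oplus d} \longrightarrow \nu^{*}\Omega_{X}((d+1)N)$, such that $\beta \circ \alpha$ is multiplication by a non-zero section $\delta \in H^{0}(Y,(d+1)N)$.
\end{enumerate}
\end{prop}
\begin{proof}
Resolve the base locus of $\mathfrak{d}$, and write $m\xi+D=M+M_{0}$ with $M$ free and big and $M_{0}$ the fixed part.
Let $Y_{1}$ be the intersection of $d-1$ general members of the moving part.
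It is smooth and irreducible. It has degree $m^{d-1}$ over $X$, because $\mathfrak{d}$ has no base point on a general fiber.

Let $\Sigma \subset X$ be a general complete intersection curve for a large multiple of $A$.
By (\ref{slopes}), Lemma \ref{system}(1), and the restriction theorem for slopes \cite[\S 7]{hl}, there is $c_{1}=O(1)$ such that over $\Sigma$ the class $\xi+c_{1}A$ is nef and $M \leq m(\xi+c_{1}A)$. Hence
\[
M^{d} \cdot A^{d-1} \leq m^{d} \deg(K_{X}+dc_{1}A)=O(1)m^{d}.
\]
Siu's inequality on $Y_{1}$ now gives $M|_{Y_{1}} \leq O(1)mA$.
By Lemma \ref{system}(2), $B-M_{0}$ is effective over a big open subset of $X$.
Together with Lemma \ref{system}(1), this shows that $cA-\xi+Z_{1}$ is big on $Y_{1}$, for some $2 \leq c=O(1)$ and some effective divisor $Z_{1}$ whose image in $X$ has codimension at least two.

Make $d$ general choices $Y_{1}, \dots, Y_{d}$.
On a suitable component of their fiber product over $X$, the $d$ tautological quotients of the pull-back of $\Omega_{X}$ are generically independent.
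Take $n$ sufficiently divisible.
After a finite extension of the function field of this component, $H=ncA$ acquires an $n$-th root $N$ \cite[Theorem 4.1.10]{laz}.
After a further extension, we can take $n$-th roots of non-zero sections of $n(N-\xi+Z_{i})$ for $i=1, \dots, d$, and of $n(N+K_{X})$.
Let $Y$ be the normalization of $X$ in the resulting field.
The first $d$ roots turn the tautological quotients into a generically injective map $\alpha$ on a big open subset of $Y$, and it extends to $Y$ by normality.
For $\beta$, take the adjugate of $\alpha$ multiplied by the last root.
\end{proof}

\subsection{Reduction Modulo $p$}

We spread out $X$ and the data of Proposition \ref{cover} over a finitely generated $\Z$-subalgebra of $\C$, which we localize whenever necessary.
By a reduction we mean the geometric fiber over a closed point of sufficiently large residue characteristic $p$, and we keep the same notation for it.
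Then $X$ and $Y$ are normal and $\nu$ is separable.
By Serre vanishing over the base, we have
\begin{align}\label{serre}
H^{1}(Y,\cO_{Y}(pN))=0.
\end{align}
Let $U$ be the smooth locus of $X$ and $F$ the absolute Frobenius morphism.
Separable finite pull-back preserves Harder--Narasimhan filtrations.
So the injection $\alpha$ shows that every torsion free sheaf $\mathcal{Q}$ on $U$ satisfies
\begin{align}\label{tensor}
\mu_{\max}(\Omega_{U} \otimes \mathcal{Q}) \leq \mu_{\max}(\mathcal{Q})+cA^{d}.
\end{align}

\begin{lem}\label{kill}
On a reduction, there are a locally free sheaf $\mathcal{G}$ of rank $p^{d}$ on $U$ with $\mu_{\max}(\mathcal{G}) \leq O(1)$ and a subspace $V \subset H^{0}(U,\mathcal{G})$ which generically generates $\mathcal{G}$, such that $e \otimes s=0$ in $H^{1}(U,\Omega_{U} \otimes \mathcal{G})$ for all $e \in H^{1}(X,\Omega_{X})$ and $s \in V$.
\end{lem}
\begin{proof}
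By (\ref{serre}), $F^{*}\alpha$ annihilates $\nu^{*}F^{*}e$. Applying $F^{*}\beta$, we see that $\delta^{p}\nu^{*}F^{*}e=0$ over $U$.
Put $l=\lceil (d+2)p/n \rceil$.
For large $p$, the sheaf $\nu_{*}\cO_{Y}((ln-(d+1)p)N)$ is globally generated.
As $\nu$ is separable, it has a section $w$ such that $u=\mathrm{Tr}_{\nu}(\delta^{p}w) \in H^{0}(X,lH)$ is non-zero.
Then $uF^{*}e=0$ in $H^{1}(U,(F^{*}\Omega_{U})(lH))$ for all $e$.

Put $l'=\lceil p/(nc) \rceil$.
Since $\eps(A)>d+1$, a fixed multiple $kA$ of $H$ separates $(d+1)k$-jets at a general point, in characteristic zero and hence on the reduction.
Taking products of sections, we see that $l'H$ separates $dp$-jets there when $p$ is large.
Therefore $V=u \cdot H^{0}(X,l'H)$ generically generates $\mathcal{G}=F_{*}\cO_{U}((l+l')H)$.
The vanishing of $e \otimes s$ follows from the projection formula.

The sheaf $F^{*}\mathcal{G}$ has a filtration with quotients $T^{j}(\Omega_{U})((l+l')H)$ for $0 \leq j \leq d(p-1)$, where $T^{j}$ is the symmetric power modulo $p$-th powers \cite{sun}.
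The map $T^{j}(\alpha)$ embeds $\nu^{*}T^{j}(\Omega_{U})$ into a direct sum of copies of $\cO(jN)$. Hence
\[
p\,\mu_{\max}(\mathcal{G}) \leq \mu_{\max}(F^{*}\mathcal{G}) \leq dpcA^{d}+(l+l')\deg H \leq O(1)p. \qedhere
\]
\end{proof}

The next lemma is proved by the method of Grauert and M\"ulich (cf. \cite[\S 3.1]{hl}).

\begin{lem}\label{gm}
Let $\mathcal{G}$ be locally free of rank $r \geq 2$ on $U$, with $\mu_{\max}(\mathcal{G}) \leq \mu$ and $\mu>0$.
Let $V$ be a finite dimensional space of sections which generically generates $\mathcal{G}$, and put $k=\lfloor r/2 \rfloor$.
After extending the ground field and shrinking $U$ to a big open subset, there are generically independent sections $s_{1}, \dots, s_{k} \in V$ and an effective divisor $Z$ such that the saturation $\mathcal{G}_{0}$ of $\bigoplus \cO s_{i}$ in $\mathcal{G}$ satisfies
\[
\deg Z \leq 2\mu, \qquad \mathcal{G}_{0} \subset \bigoplus \cO(Z)s_{i}, \qquad \mu_{\max}(\mathcal{G}/\mathcal{G}_{0}) \leq 4\mu.
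\]
\end{lem}
\begin{proof}
Extend the ground field to the function field of $V^{k}$, and let $(s_{i})$ be the generic tuple.
As $\deg \mathcal{G}_{0} \geq 0$, the quotient $\mathcal{Q}=\mathcal{G}/\mathcal{G}_{0}$ has slope at most $2\mu$.
Let $\mathcal{Q}_{t}$ be the step of its Harder--Narasimhan filtration which collects the slopes greater than $t$.
Then $\overline{\mathcal{Q}}=\mathcal{Q}/\mathcal{Q}_{2\mu}$ is non-zero and has $\mu_{\max} \leq 2\mu$.
Take a section $s \in V$, defined over the original field, whose image $\overline{s}$ in $\overline{\mathcal{Q}}$ is non-zero.
On a big open subset, the saturation of $\cO\overline{s}$ is $\cO(Z)\overline{s}$ for an effective divisor $Z$.
We have $\deg Z \leq 2\mu$, and every non-zero subsheaf of $\overline{\mathcal{Q}}/\cO(Z)\overline{s}$ has slope at most $4\mu$.

Let $\mathcal{G}_{1} \subset \mathcal{G}$ be the preimage of $\mathcal{Q}_{4\mu}$.
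Let $\partial_{i}$ be the derivation of the new ground field with $\partial_{i}s_{i}=s$ and $\partial_{i}s_{j}=0$ for $j \neq i$.
It acts on $\mathcal{G}$, and the composite of $\partial_{i} \colon \mathcal{G}_{1} \longrightarrow \mathcal{G}$ with the projection to $\overline{\mathcal{Q}}$ is $\cO$-linear.
Together these composites give
\[
\Phi \colon \mathcal{G}_{1} \longrightarrow \overline{\mathcal{Q}}^{\oplus k}, \qquad \Phi \Bigl( \sum a_{i}s_{i} \Bigr)=(a_{i}\overline{s})_{i}.
\]
The induced map $\mathcal{Q}_{4\mu} \longrightarrow (\overline{\mathcal{Q}}/\cO(Z)\overline{s})^{\oplus k}$ vanishes by comparison of slopes.
So we may regard $\Phi$ as a map $\mathcal{G}_{1} \longrightarrow \bigoplus \cO(Z)s_{i} \subset \mathcal{G}(Z)$ which is the identity on $\mathcal{G}_{0}$.
In particular, $\mathcal{G}_{0} \subset \bigoplus \cO(Z)s_{i}$.
Moreover, $\id-\Phi$ embeds $\mathcal{Q}_{4\mu}$ into $\mathcal{G}(Z)$, which has $\mu_{\max} \leq 3\mu$. Hence $\mathcal{Q}_{4\mu}=0$.
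\end{proof}

\begin{proof}[Proof of Theorem \ref{picard}]
(1) Take Cartier divisors $D_{1}, \dots, D_{\rho}$ which form a basis of $N^{1}(X)_{\Q}$. Let $e_{1}, \dots, e_{\rho} \in H^{1}(X,\Omega_{X})$ be their classes.
For an effective Weil divisor $Z$, these classes define an extension
\[
0 \longrightarrow \Omega_{U}(Z) \longrightarrow \mathcal{W}_{Z} \longrightarrow \cO_{U}^{\oplus \rho} \longrightarrow 0.
\]

On a reduction, apply Lemma \ref{gm} to the sheaf of Lemma \ref{kill}, and consider the maps
\[
H^{1}(U,\Omega_{U})^{\oplus k} \longrightarrow H^{1}(U,\Omega_{U} \otimes \mathcal{G}_{0}) \longrightarrow H^{1}(U,\Omega_{U}(Z))^{\oplus k}.
\]
The classes $e_{j} \otimes s_{i}$ vanish in $H^{1}(U,\Omega_{U} \otimes \mathcal{G})$.
So in the middle group they span a space of dimension at most $h^{0}(U,\Omega_{U} \otimes \mathcal{G}/\mathcal{G}_{0})$.
This number is at most $O(1)k$ by (\ref{tensor}) and Lemma \ref{sections}.
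Therefore the $e_{j}$ span a space of dimension $O(1)$ in $H^{1}(U,\Omega_{U}(Z))$, and we obtain
\begin{align}\label{many}
\deg Z \leq O(1), \qquad h^{0}(U,\mathcal{W}_{Z}) \geq \rho-O(1).
\end{align}
Shrinking $U$ to a big open subset does not change this $h^{0}$.

Effective divisors of bounded degree on the fibers of our model are parametrized by a scheme of finite type over the base.
On this scheme $h^{0}(U,\mathcal{W}_{Z})$ is a constructible function, since it counts the sections of the reflexive extension to $X$, whose formation commutes with passing to general fibers.
The locus where (\ref{many}) holds is thus constructible, and it has dense image in the base.
Hence (\ref{many}) holds for some $Z$ over $\C$.

Over $\C$, a section of $\mathcal{W}_{Z}$ with image $(c_{j}) \in \C^{\rho}$ is a rational $1$-form $\eta$ such that $\eta-\sum c_{j}\, d\log g_{j}$ is locally a section of $\Omega_{U}(Z)$, where $g_{j}$ is a local equation of $D_{j}$.
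Then $d\eta$ is a section of $\Omega_{U}^{2}(2Z)$.
By Lemma \ref{sections}, both $\Omega_{U}(Z)$ and $\Omega_{U}^{2}(2Z)$ have $h^{0}=O(1)$.
So the vectors $(c_{j})$ which come from closed forms $\eta$ fill a subspace of codimension $O(1)$.
The residue divisor of a closed rational $1$-form on $\tX$ is homologous to zero.
Pushing it forward to $X$, we see that for these vectors $\sum c_{j}D_{j}$ is numerically equivalent to a combination of components of $Z$.
Thus $R=Z_{\mathrm{red}}$ works.

(2) Take an effective $\Q$-divisor $\Q$-linearly equivalent to the big divisor $2CA'-A$ on a common resolution, and let $\Theta$ be its push-forward to $X$. Then $\deg \Theta=O(1)$.
Suppose that $\deg E$ is so large that
\[
c \ord_{E}\Theta<1/2 \quad \text{and} \quad (d+1)cA^{d}<(\deg E)/2.
\]
Both hold once $\deg E$ exceeds a constant $O(1)$.
We add $E$, $\Theta$, and the contraction to our data, and derive a contradiction on a reduction.

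By the second inequality, some component $\widetilde{E}$ of $\nu^{-1}(E)$ has $\ord_{\widetilde{E}}\delta \leq 1/2$, where we normalize $\ord_{\widetilde{E}}$ to extend $\ord_{E}$.
Let $g_{\kappa}$ be local equations of a Cartier multiple of $E$; the multiple is prime to $p$ as $p$ is large.
Since $\beta \circ \alpha=\delta$, some component $\alpha_{i}$ of $\alpha$ satisfies $\ord_{\widetilde{E}}\alpha_{i}(d\log g_{\kappa}) \leq -1/2$.
The differences of the $\alpha_{i}(d\log g_{\kappa})^{p}$ form a cocycle with values in $\cO_{Y}(pN)$, which is a coboundary by (\ref{serre}).
So there is a rational section $\tau$ of $\cO_{Y}(pN)$, regular outside $\nu^{-1}(E)$, with $\ord_{\widetilde{E}}\tau \leq -p/2$.

Now $\tau^{n}$ is a rational section of $\nu^{*}\cO(pH)$.
The $j$-th coefficient of its characteristic polynomial over $X$ is a rational section of $\cO(jpH)$ which is regular outside $E$.
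For some $j>0$, this coefficient has a pole of order at least $jpn/2$ along $E$.
Dividing its divisor by $jpn$, we get $\Delta \sim_{\Q} cA$ which is effective outside $E$ and has $\ord_{E}\Delta \leq -1/2$.

The divisor $\Delta+c\Theta$ is $\Q$-linearly equivalent to the pull-back of $2cCA'$ to $X$.
Its push-forward to $X'$ is effective, because $E$ is contracted and $X \dashrightarrow X'$ is a birational contraction.
It is the pull-back of this push-forward, so it is effective.
But its coefficient along $E$ is negative, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:prf}

The results of \S \ref{sec:pol} and \S \ref{sec:pic} combine to give the following alternative.

\begin{prop}\label{alternative}
Fix integers $d, a \geq 2$. There is an integer $e$ such that every primitive system $(X,f)$ of dimension $d$ with $\lambda_{1}(f^{\pm 1})<a$ satisfies one of the following.
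\begin{enumerate}
\item All but at most $e$ eigenvalues of $f^{*}$ on $N^{1}(X)$, counted with multiplicity, are roots of unity.
\item There are a $d$-dimensional variety $X' \subset \P^{e}$, with hyperplane class $H$, and a twisted birational map $f'$ of $X'$ such that $(H+f'^{*}H)^{d} \leq e$ and $\lambda_{i}(f')=\lambda_{i}(f)$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
If $K_{X}$ is big, then $f^{*}$ fixes a big class. So $\lambda_{1}(f)=1$, and (1) holds by Kronecker's theorem.
Suppose that $K_{X}$ is not big.
Take $(X_{D},A)$ as in Proposition \ref{polarization}, and let $C'$ and $R$ be given by Theorem \ref{picard} for this pair.
We measure degrees on $X_{D}$ with respect to $A$, so the prime divisors on $X$ which are contracted on $X_{D}$ have degree zero.
Put $\kappa=(2a)^{d-1}$ and $m=C'+d+1$.

Let $\mathcal{E}_{i}$ be the set of prime divisors on $X$ of degree at most $\kappa^{i}C'$.
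By Proposition \ref{polarization}(3), (4) and Theorem \ref{picard}(2), we have $f(\mathcal{E}_{i}) \subset \mathcal{E}_{i+1}$.
Let $\mathcal{R} \subset \mathcal{E}_{0}$ be the finite set consisting of the components of $R$ and the divisors contracted on $X_{D}$.
Its members span a subspace of codimension at most $C'$ in $N^{1}(X)_{\Q}$.

(i) Suppose that $\mathcal{E}_{m} \setminus \mathcal{R}$ has fewer than $m$ elements.
Then $\mathcal{E}_{i}=\mathcal{E}_{i+1}$ for some $i<m$, and $f$ permutes this finite set.
So $f^{*}$ has finite order on an invariant subspace of codimension at most $C'$, and (1) holds.

(ii) Suppose that $\mathcal{E}_{m} \setminus \mathcal{R}$ has at least $m$ elements.
By Corollary \ref{function}, there is a non-constant rational function of degree at most some $B=O(1)$.
For a non-constant function $\phi$, let $M_{\phi}$ be the nef class $\phi^{*}\cO_{\P^{1}}(1)$ on a model where $\phi$ is a morphism. Then $\deg \phi=M_{\phi} \cdot A^{d-1}$, and
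\[
\deg f^{*}\phi \leq \kappa\, f^{*}M_{\phi} \cdot (f^{*}A)^{d-1}=\kappa \deg \phi.
\]
Let $F_{i} \subset K(X)$ be the field generated over $K$ by the functions of degree at most $\kappa^{i}B$.
These fields are Galois stable and increasing, $F_{0} \neq K$, and $f^{*}F_{i} \subset F_{i+1}$.
For some $i<d$, the fields $F_{i}$ and $F_{i+1}$ have the same algebraic closure in $K(X)$, and this closure is $f^{*}$-stable.
By Remark \ref{descent}, $F_{d}$ has transcendence degree $d$.

Take algebraically independent functions $\phi_{1}, \dots, \phi_{d}$ of degree $O(1)$.
Siu's inequality gives $M_{\phi_{j}} \leq O(1)A$, so
\[
[K(X):K(\phi_{1}, \dots, \phi_{d})]=M_{\phi_{1}} \cdots M_{\phi_{d}}=O(1).
\]
Hence $F_{i}=F_{i+1}$ for some $i$ with $d \leq i=O(1)$, and this field is generated by $r=O(1)$ functions $\phi_{1}, \dots, \phi_{r}$ of degree $O(1)$.
The field $f^{*}F_{i}$ is contained in $F_{i}$ and has the same finite index in $K(X)$, so it equals $F_{i}$.
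Thus $f$ induces a twisted birational map $f'$ of the image $X'$ of $(1:\phi_{1}:\cdots:\phi_{r})$.
The pull-back of $H$ is nef and big, so $f$ and $f'$ have the same dynamical degrees.
Finally, $H \leq \sum M_{\phi_{j}} \leq O(1)A$, and hence $(H+f'^{*}H)^{d}=O(1)$. Therefore (2) holds.
\end{proof}

We can now complete the proof of Theorem \ref{main}. The assertion on entropy follows from the one on dynamical degrees, which we restate.

\begin{thm}
For each $n$, the dynamical degrees of automorphisms on complex projective varieties of dimension at most $n$ form a well-ordered set.
\end{thm}
\begin{proof}
First we show that the dynamical degrees of primitive systems of a fixed dimension $d$ form a well-ordered set.
Suppose that $\lambda_{i}(f_{j})$ is strictly decreasing for some $i$ and some sequence $(X_{j},f_{j})$ of such systems. Then $0<i<d$.
By Remark \ref{basic}, there is an integer $a \geq 2$ with $\lambda_{1}(f_{j}^{\pm 1})<a$ for all $j$.
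After passing to a subsequence, the same case of Proposition \ref{alternative} holds for all $j$.

Suppose (1) holds.
The eigenvalues of $f_{j}^{*}$ other than roots of unity are algebraic integers of degree at most $e$, all of whose conjugates have absolute value less than $a$.
There are only finitely many such numbers.
By Remark \ref{eigen}, $\lambda_{i}(f_{j})$ takes only finitely many values, a contradiction.

Suppose (2) holds. Then we get a contradiction to Proposition \ref{bounded}.

Now we argue by induction on $n$, the case $n=0$ being trivial.
By Lemma \ref{reduction} and (\ref{product}), every dynamical degree of an automorphism in dimension $n$ is the product of a dynamical degree of a primitive system of dimension at most $n$ and a dynamical degree of an automorphism in dimension less than $n$.
Finite unions and pairwise products of well-ordered sets of positive real numbers are well-ordered. This proves the theorem.
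\end{proof}

\end{document}
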